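# Localizing invariants of polynomial extensions are determined by one variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tabuada proved that $E_n$-regularity implies $E_{n-1}$-regularity for continuous localizing invariants $E$, tested against compact objects. We remove both hypotheses and replace the implication by a formula. For every localizing invariant,
$$E(\mathcal A[t_1,\dots,t_m])\simeq E(\mathcal A)\oplus NE(\mathcal A)\oplus\Sigma NE(\mathcal A)\oplus\dots\oplus\Sigma^{m-1}NE(\mathcal A).$$
We also show that the Bass group $NK_n(R)$ of any ring is naturally isomorphic to a countably infinite direct sum of copies of itself.

## 1. Introduction

Let $k$ be a commutative ring or an $\mathbb E_\infty$-ring. Let $\mathrm{Cat}_k$ be the ∞-category of small idempotent complete $k$-linear stable ∞-categories. For an ordinary ring $k$, these are the dg categories up to Morita equivalence [Co].

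A *localizing invariant* is a functor $E:\mathrm{Cat}_k\to\mathcal M$ to a stable ∞-category that sends $0$ to $0$ and exact sequences to cofibre sequences. It is *continuous* if it also preserves filtered colimits. We do not assume continuity.

Let $NE(\mathcal A)$ be the fibre of the map $E(\mathcal A[t])\to E(\mathcal A)$ given by $t\mapsto0$. Then $NE$ is again a localizing invariant. For $b\in\mathcal M$ put $E^b_n(\mathcal A)=[\Sigma^nb,E(\mathcal A)]$. We call $\mathcal A$ *$E_n^b$-regular* if $E_n^b(\mathcal A)\to E^b_n(\mathcal A[t_1,\dots,t_m])$ is bijective for all $m$.

### Previous results

* Vorst [Vo] and Dayton–Weibel [DW] proved that $K_n$-regular rings are $K_{n-1}$-regular. Tabuada [Ta] proved that $E^b_n$-regular dg categories are $E^b_{n-1}$-regular, provided that $E$ is continuous and $b$ is compact.
* Cortiñas–Haesemeyer–Walker–Weibel [CHWW] expressed $N^2K_n$ of a commutative $\mathbb Q$-algebra as an infinite sum of copies of $NK_n$ and $NK_{n-1}$.
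* Using the Farrell–Jones conjecture for $\mathbb Z^m$, Davis [Da] showed for every ring that $K_n(R)=K_n(R[t_1,\dots,t_m])$ if $NK_q(R)=0$ for $n-m<q\le n$. He conjectured a formula for $N^mK_n(R)$, which Haesemeyer–Weibel [HW] proved. For $m=2$ it reads $N^2K_n(R)\cong\bigoplus_\rho\big(NK_n(R)\oplus NK_{n-1}(R)\big)$, where $\rho$ runs over the rational rays in the open quadrant.
* Bunke–Kasprowski–Winges [BKW] extended the known cases of the Farrell–Jones conjecture to continuous localizing invariants, tested against compact objects.
* Farrell [Fa] showed that a nonzero Nil group is not finitely generated. Lafont–Prassidis–Wang [LPW] showed that each of its finite direct summands occurs with infinite multiplicity.

### New results

Write $\mathcal A^{(I)}$ for the coproduct of copies of $\mathcal A$ indexed by a set $I$. Its objects are the finitely supported families of objects of $\mathcal A$.

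**Theorem A.** *For every localizing invariant $E$ there are equivalences, natural in $\mathcal A$:*

1. $N^2E(\mathcal A)\simeq NE(\mathcal A^{(\mathbb N)})\oplus\Sigma NE(\mathcal A^{(\mathbb N)})$;
2. $NE(\mathcal A^{(\mathbb N)})\simeq NE(\mathcal A)$;
3. $E(\mathcal A[t_1,\dots,t_m])\simeq E(\mathcal A)\oplus\bigoplus_{i=0}^{m-1}\Sigma^iNE(\mathcal A)$, *compatibly with the inclusions of $E(\mathcal A)$.*

**Corollary B.** *Let $E$ be any localizing invariant and $b$ any object of $\mathcal M$. The map $E^b_n(\mathcal A)\to E^b_n(\mathcal A[t_1,\dots,t_m])$ is bijective if and only if $NE^b_q(\mathcal A)=0$ for $n-m<q\le n$.*

*Hence $\mathcal A$ is $E^b_n$-regular if and only if $NE^b_q(\mathcal A)=0$ for all $q\le n$. In particular, $E_n^b$-regularity implies $E^b_{n-1}$-regularity.*

**Corollary C.** *For every ring $R$ and every $n\in\mathbb Z$ there are natural isomorphisms*
$$NK_n(R)\cong\bigoplus_{\mathbb N}NK_n(R),\qquad K_n(R[t_1,\dots,t_m])\cong K_n(R)\oplus\bigoplus_{i=0}^{m-1}NK_{n-i}(R).$$
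*The same holds for ring spectra and for quasi-compact quasi-separated schemes.*

Corollary B removes both hypotheses from Tabuada's theorem and gives an exact criterion. It applies, for instance, to the spectrum-valued invariants $TC$, $TP$, $HC^-$, $HP$ and $p$-completed $K$-theory.

Part (1) of Theorem A extends the Haesemeyer–Weibel formula from $K$-groups of rings to all localizing invariants, by a proof that does not use the Farrell–Jones conjecture. To my knowledge, parts (2) and (3) are new even for $K$-groups of general rings. For those groups, (2) is easy once a prime is inverted, and the content is the integral statement.

In §3 we cut a quadrant of $\mathbb Z^2$ along its diagonal and obtain
$$N^2E\simeq N^2E\oplus N^2E\oplus NE\oplus\Sigma NE.$$
In §5 we iterate this along the Stern–Brocot tree to prove (1). In §6 we prove (2) using Frobenius and Verschiebung. The two lemmas of §4 take the place of continuity.

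## 2. Preliminaries

Put $\mathrm{Cat}=\mathrm{Cat}_{\mathbb S}$ and $\mathbf 1=\mathrm{Perf}\,\mathbb S$. We use the following standard facts; see [BGT] for the framework.

* Tensoring with a category preserves exact sequences, and so do filtered colimits.
* A cofibre sequence of exact functors $f'\to f\to f''$ gives $E(f)=E(f')+E(f'')$.

Given $E$ on $\mathrm{Cat}_k$, the functor $\mathcal B\mapsto E(-\otimes\mathcal B)$ is a localizing invariant $\mathrm{Cat}\to\mathrm{Fun}(\mathrm{Cat}_k,\mathcal M)$, after enlarging the universe. The target of our invariants is arbitrary. So **it suffices to prove (1) and (2) for $k=\mathbb S$ and $\mathcal A=\mathbf 1$**, and naturality in $\mathcal A$ follows. We work in this setting until §7.

Write $E(A)=E(\mathrm{Perf}\,A)$ and
$$N=NE(\mathbb S),\qquad M=N^2E(\mathbb S).$$
For a set $I$, the functor $E^I=E((-)^{(I)})$ is a localizing invariant. A superscript $I$, as in $N^I$ or $M^I$, means that the object is formed using $E^I$. We must prove
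$$M\simeq N^{\mathbb N}\oplus\Sigma N^{\mathbb N}\qquad\text{and}\qquad N^{\mathbb N}\simeq N .$$

Identities between maps are meant in the homotopy category of $\mathcal M$. The kernels and cokernels we take there are split. We often use the same letter for a functor and the map it induces.

Polynomial rings over $\mathbb S$ are monoid rings: $\mathbb S[t]=\Sigma^\infty_+\mathbb N$. Our maps between such rings, and between their monomial quotients, come from maps of commutative monoids with zero. Identities between them can therefore be checked on monomials.

Let $u=t^{-1}$. Let $\mathrm{Nil}$ be the thick subcategory of $\mathbb S[u]$-modules generated by $\mathbb S=\mathbb S[u]/u$. There is an exact sequence
$$\mathrm{Nil}\to\mathrm{Perf}\,\mathbb S[u]\to\mathrm{Perf}\,\mathbb S[t^{\pm1}],\tag{2.1}$$
with boundary map $\partial:E(\mathbb S[t^{\pm1}])\to\Sigma E(\mathrm{Nil})$.

The functor $z:\mathbf 1\to\mathrm{Nil}$ that lets $u$ act by zero is split by the forgetful functor. Let $\nu$ be the cokernel of $E(z)$, and let $\bar\partial$ be the composite of $\partial$ with the projection to $\Sigma\nu$. Let $j_\pm:N\to E(\mathbb S[t^{\pm1}])$ be induced by $t\mapsto t^{\pm1}$.

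For a lattice $\Lambda$, the action of $\Lambda$ on the free module of rank one gives the assembly map
$$\alpha_\Lambda:B\Lambda_+\otimes E(\mathbb S)\to E(\mathbb S[\Lambda]).$$
It is natural in $\Lambda$ and compatible with products of lattices. All these maps are natural in $E$.

**Theorem 2.1 (fundamental theorem; see [Sa], [KK]).** *The map*
$$(j_+,\alpha_{\mathbb Z},j_-):N\oplus\big(S^1_+\otimes E(\mathbb S)\big)\oplus N\to E(\mathbb S[t^{\pm1}])$$
*is an equivalence. The map $\bar\partial$ vanishes on the last two summands, and $\bar\partial j_+:N\to\Sigma\nu$ is an equivalence.*

We recall how this form follows from the projective line
$$\mathcal P=\mathrm{Perf}\,\mathbb S[t]\times_{\mathrm{Perf}\,\mathbb S[t^{\pm1}]}\mathrm{Perf}\,\mathbb S[u].$$
It has the full exceptional pair $\mathcal O(-1),\mathcal O$ [Lu, §7.2.2]. The object $\kappa=(0,\mathbb S)$ is the cofibre of a map $\mathcal O(-1)\to\mathcal O$. So $\mathcal O$ and $\kappa$ identify $E(\mathcal P)$ with $E(\mathbb S)^{\oplus2}$.

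The exact sequence $\mathrm{Nil}\to\mathcal P\to\mathrm{Perf}\,\mathbb S[t]$ maps to (2.1). In its triangle, $z$ maps isomorphically to the summand $\kappa$, and the summand $\mathcal O$ maps isomorphically to $E(\mathbb S)\subset E(\mathbb S[t])$. Cancelling these summands shows that $\bar\partial j_+$ is invertible.

The boundary of the automorphism $u$ is, up to sign, the class of $\mathbb S[u]/u$. That is, $\partial\alpha_{\mathbb Z}=(0,\pm\Sigma z)$ on $E(\mathbb S)\oplus\Sigma E(\mathbb S)$. Thus the triangle of (2.1) splits as stated.

We label the three summands $+,0,-$. The substitution $t\mapsto t^{-1}$ exchanges $+$ and $-$ and preserves $0$.

## 3. Subdividing a quadrant

Let $\Lambda=\mathbb Z^2$, write $\mathbb S[\Lambda]=\mathbb S[x^{\pm1},y^{\pm1}]$, and put $G=E(\mathbb S[\Lambda])$. The object $M$ is the joint kernel of the two evaluation maps from $E(\mathbb S[x,y])$ to $E(\mathbb S[x])$ and $E(\mathbb S[y])$.

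Put $u=x^{-1}$ and $v=y^{-1}$. Let $\mathrm{Nil}_2=\mathrm{Nil}\otimes\mathrm{Nil}$, the thick subcategory of $\mathbb S[u,v]$-modules generated by $\mathbb S$. Define functors $\mathrm{Nil}\to\mathrm{Nil}_2$ by $z_1=\mathrm{id}\otimes z$ and $z_2=z\otimes\mathrm{id}$. Let $\nu_2$ be the joint cokernel of $E(z_1)$ and $E(z_2)$.

Consider the substitutions
$$f_1:(x,y)\mapsto(x,xy),\qquad f_2:(x,y)\mapsto(xy,y).$$
They act on $\mathbb S[u,v]$ by the same formulas. Restriction of scalars along $f_j$ defines a functor $r_j:\mathrm{Nil}_2\to\mathrm{Nil}_2$. Checking on monomials gives
$$r_jz_i\simeq z_jc_{ij},\tag{3.1}$$
where $c_{ii}=\mathrm{id}$, and for $i\ne j$ the functor $c_{ij}$ is the forgetful functor followed by $z$. In particular $r_j$ acts on $\nu_2$.

Let $(a,b)$ be a basis of $\Lambda$. Applying Theorem 2.1 in both variables splits $G$ into nine summands, indexed by $\{+,0,-\}^2$. Let $\iota_{a,b}:M\to G$ be the inclusion of the summand $(+,+)$. Let
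$$\rho_{a,b}:G\to\Sigma^2E(\mathrm{Nil}_2)\to\Sigma^2\nu_2$$
be the boundary in the second variable, followed by the boundary in the first and by the projection.

By Theorem 2.1, $\rho_{a,b}$ kills the other eight summands, and
$$\beta=\rho_{a,b}\,\iota_{a,b}:M\to\Sigma^2\nu_2$$
is an equivalence. By transport of structure, $\beta$ does not depend on the basis.

From now on, $(a,b)$ is the standard basis.

**Lemma 3.1.** *We have $\rho_{a,a+b}=r_1\rho_{a,b}$ and $\rho_{a+b,b}=r_2\rho_{a,b}$.*

*Proof.* The two boundaries defining $\rho_{a,b}$ belong to the exact sequences
$$\mathcal T\to\mathrm{Perf}\,\mathbb S[u^{\pm1},v]\to\mathrm{Perf}\,\mathbb S[\Lambda],\qquad \mathrm{Nil}_2\to\mathcal T_v\to\mathcal T.$$
Here $\mathcal T_v$ is the thick subcategory of $\mathbb S[u,v]$-modules generated by $\mathbb S[u]$.

For $\rho_{a,a+b}$, replace $v$ by $uv$. The first sequence does not change. Restriction along $\mathbb S[u,uv]\subset\mathbb S[u,v]$ sends $\mathbb S[u]$ to $\mathbb S[u]$ and commutes with inverting $u$. It therefore gives a map between the two versions of the second sequence, which is $r_1$ on the left and the identity on $\mathcal T$. This proves the first identity.

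Taking the boundaries in the other order changes every $\rho$ by the same sign. The second identity follows by symmetry. ∎

**Proposition 3.2.** *There is a decomposition $M\simeq M\oplus M\oplus(N\oplus\Sigma N)$. The inclusions $s_1,s_2$ and projections $\theta_1,\theta_2$ of its first two summands satisfy:*

* *(a) $s_i$ is the restriction to $M$ of base change along $f_i$ on $E(\mathbb S[x,y])$;*
* *(b) $\beta\theta_i=r_i\beta$.*

*Proof.* Let $\ell:\Lambda\to\mathbb Z$ be surjective. A splitting of $\ell$ identifies $\mathbb S[\Lambda]$ with $\mathbb S[\ker\ell][t^{\pm1}]$. Let $h_\ell\in\mathrm{End}(G)$ be the projector onto the summand $+$ for the variable $t$, so that
$$h_\ell=j_+(\bar\partial j_+)^{-1}\bar\partial .$$

This projector does not depend on the splitting. Indeed, $j_+$ is the map to $G$ from the kernel of $E(\mathbb S[\ell\ge0])\to E(\mathbb S[\ell=0])$. The map $\bar\partial$ is the boundary for the localization $\mathbb S[\ell\le0]\to\mathbb S[\Lambda]$, taken modulo the summand that comes from modules over the quotient $\mathbb S[\ell=0]$. Neither description involves a splitting.

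The projectors onto the summands $-$ and $0$ are $h_{-\ell}$ and $g_\ell:=1-h_\ell-h_{-\ell}$. For every basis $(\lambda,\mu)$ of $\mathrm{Hom}(\Lambda,\mathbb Z)$, we claim:

* (R1) $h_{\pm\lambda}$ commutes with $h_{\pm\mu}$.
* (R2) $h_{\lambda+\mu}h_\lambda h_\mu=h_\lambda h_\mu$.
* (R3) $h_\ell\, g_\lambda g_\mu=0$ for every surjective $\ell$.

For (R1), these projectors are all diagonal in the nine-term decomposition for the dual basis.

For (R2), the quadrant $\{\lambda,\mu\ge0\}$ lies in the half-plane $\{\lambda+\mu\ge0\}$ and meets its boundary only at $0$. Hence the composite
$$\mathbb S[\lambda,\mu\ge0]\to\mathbb S[\lambda+\mu\ge0]\to\mathbb S[\lambda+\mu=0]$$
factors through the augmentation, and so kills $M$. The inclusion of the summand $(+,+)$ therefore factors through the map $j_+$ for $\lambda+\mu$.

For (R3), the summand $(0,0)$ is included by $\alpha_\Lambda$, whatever the basis. Completing $\ell$ to a basis shows that $h_\ell\alpha_\Lambda=0$.

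Now let $(\lambda,\mu)$ be dual to $(a,b)$, and put $\delta=\lambda-\mu$. Any two of $\lambda,\mu,\delta$ form a basis, so all the projectors below commute. By (R2),
$$h_\lambda h_\mu h_\delta=h_\delta h_\mu,\qquad h_\lambda h_\mu h_{-\delta}=h_\lambda h_{-\delta},\qquad h_{-\lambda}h_\mu g_\delta=h_{-\lambda}h_\mu h_{-\delta}g_\delta=0.$$
By (R3), $g_\lambda h_\mu g_\delta=0$. The last two identities give $h_\lambda h_\mu g_\delta=g_\delta h_\mu$. Multiplying $1=h_\delta+h_{-\delta}+g_\delta$ by $h_\lambda h_\mu$, we obtain
$$h_\lambda h_\mu=h_\delta h_\mu+h_\lambda h_{-\delta}+g_\delta h_\mu .$$

The right side is a sum of orthogonal idempotents. The bases dual to $(\delta,\mu)$ and $(\lambda,-\delta)$ are $(a,a+b)$ and $(a+b,b)$. So the first two images are copies of $M$, included by $\iota_{a,a+b}$ and $\iota_{a+b,b}$. The third image is the summand $(0,+)$ for $(a,a+b)$, which is $S^1_+\otimes N=N\oplus\Sigma N$. This is the required decomposition.

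By construction, $\iota_{a,b}s_1=\iota_{a,a+b}$. Since $E(\mathbb S[x,y])\to G$ is split injective, this gives (a) for $i=1$. Also $\iota_{a,a+b}\theta_1=h_\delta h_\mu\iota_{a,b}$. Applying $\rho_{a,a+b}$ and Lemma 3.1 gives
$$\beta\theta_1=\rho_{a,a+b}\,\iota_{a,b}=r_1\beta.$$
The case $i=2$ is the same. ∎

## 4. Two substitutes for continuity

The first lemma is a mapping telescope built from a lax colimit, a device familiar from Efimov's work [Ef]. We include a proof.

**Lemma 4.1.** *Let $\mathcal A_0\xrightarrow{\sigma}\mathcal A_1\xrightarrow{\sigma}\cdots$ be a sequence in $\mathrm{Cat}$ with colimit $\mathcal A_\infty$. For every localizing invariant there is a cofibre sequence, natural in the sequence,*
$$E\Big(\bigoplus_n\mathcal A_n\Big)\xrightarrow{1-\sigma}E\Big(\bigoplus_n\mathcal A_n\Big)\to E(\mathcal A_\infty),$$
*whose second map is the canonical one.*

*Proof.* Let $\mathcal L$ be the category of sequences $X=(X_n\in\mathcal A_n,\ \sigma X_n\to X_{n+1})$ whose structure maps are eventually equivalences. Let $\mathcal L^0$ be the subcategory of sequences that are eventually zero.

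Let $\mathcal L_n\subset\mathcal L$ consist of the sequences whose structure maps are equivalences from index $n$ on. The functor $\mathcal L_n\to\mathcal A_n$, $X\mapsto X_n$, has the fully faithful left adjoint
$$i(A)=(0,\dots,0,A,\sigma A,\sigma^2A,\dots).$$
Hence it forms an exact sequence with its kernel. Taking the colimit over $n$ gives an exact sequence $\mathcal L^0\to\mathcal L\to\mathcal A_\infty$.

Put $i^0(A)=(0,\dots,0,A,0,\dots)$. We obtain functors $i:\bigoplus\mathcal A_n\to\mathcal L$ and $i^0:\bigoplus\mathcal A_n\to\mathcal L^0$, and a cofibre sequence $i\sigma\to i\to i^0$. It remains to show that $E(i^0)$ and $E(i)$ are invertible.

The functor $p^0(X)=(X_n)_n$ is left inverse to $i^0$. For $X\in\mathcal L^0$, let $X^{\ge n}$ be obtained by replacing the terms below $n$ by zero. There is a natural cofibre sequence
$$\bigoplus_{n\ge1}X^{\ge n}\to\bigoplus_{n\ge0}X^{\ge n}\to i^0p^0X,$$
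in which the sums are finite for each $X$. Additivity gives $E(i^0p^0)=1$.

The functor $p(X)=(\mathrm{cofib}(\sigma X_{n-1}\to X_n))_n$, with $X_{-1}=0$, is left inverse to $i$. Let $X_{\le n}\in\mathcal L_n$ agree with $X$ up to index $n$, and put $X_{\le-1}=0$. Then $X/X_{\le n}=0$ for large $n$, and there is a natural cofibre sequence
$$ipX\to\bigoplus_{n\ge-1}X/X_{\le n}\to\bigoplus_{n\ge0}X/X_{\le n}.$$
Additivity gives $E(ip)=1$. ∎

Let $\mathsf K$ be the additive category with the same objects as $\mathrm{Cat}$ and with
$$\mathsf K(\mathcal C,\mathcal B)=K_0\mathrm{Fun}^{\rm ex}(\mathcal C,\mathcal B).$$
By additivity, $E$ induces an additive functor from $\mathsf K$ to the homotopy category of $\mathcal M$.

Let $Y(\mathcal B)$ be the restriction of the presheaf $\mathsf K(-,\mathcal B)$ to the compact objects of $\mathrm{Cat}$. For compact $\mathcal C$, the functor $\mathrm{Fun}^{\rm ex}(\mathcal C,-)$ preserves filtered colimits. Hence $Y$ preserves filtered colimits and coproducts.

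**Lemma 4.2.** *Let $d:\mathcal P_1\to\mathcal P_0$ and $d':\mathcal P'_1\to\mathcal P'_0$ be morphisms in $\mathsf K$ between coproducts of compact categories. Suppose that $Y(d)$ and $Y(d')$ are injective and have isomorphic cokernels. Then $E(d)$ and $E(d')$ have equivalent cofibres.*

*Proof.* Every element of $K_0$ of a stable category is the class of an object. Moreover, $[X]=[X']$ if and only if there are triangles $U\to X\oplus Z\to V$ and $U\to X'\oplus Z\to V$ [Th, Lemma 2.4]. It follows that $K_0$ commutes with products of stable categories.

Let $\mathcal P=\bigoplus\mathcal C_i$ with each $\mathcal C_i$ compact. Then $Y(\mathcal P)$ is a sum of representable presheaves, hence projective, and
$$\mathsf K(\mathcal P,\mathcal B)=\prod_i\mathsf K(\mathcal C_i,\mathcal B)=\mathrm{Hom}(Y(\mathcal P),Y(\mathcal B)).$$

The complexes $Y(d)$ and $Y(d')$ are projective resolutions of the same presheaf. So $d$ and $d'$ are homotopy equivalent as two-term complexes in $\mathsf K$, and the same is true of $E(d)$ and $E(d')$.

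Complete a homotopy equivalence to a morphism of triangles. For each $T\in\mathcal M$, it identifies the kernels and the cokernels of $[T,E(d)]$ and $[T,E(d')]$. The long exact sequences show that the map on cofibres is an equivalence. ∎

A general comparison of continuous and $\aleph_1$-continuous invariants is proved in [RSW]. We will not need it.

## 5. Proof of Theorem A(1)

Let $W$ be the set of finite words in the letters $1,2$. The set of nonempty words is $W'=W1\sqcup W2$, so $M^{W'}=M^W\oplus M^W$. Proposition 3.2, applied to $E^W$, gives maps
$$s:M^{W'}\to M^W,\qquad\theta:M^W\to M^{W'},\qquad\theta s=1,\qquad\mathrm{fib}\,\theta\simeq N^W\oplus\Sigma N^W.$$
The decomposition $W=W'\sqcup\{\emptyset\}$ gives an inclusion and a projection
$$\epsilon:M^{W'}\to M^W,\qquad\pi:M^W\to M^{W'},\qquad\pi\epsilon=1,\qquad\mathrm{fib}\,\pi\simeq M.$$

We will show that both
$$\pi(\epsilon-s)=1-\pi s\qquad\text{and}\qquad\theta(\epsilon-s)=\theta\epsilon-1$$
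are invertible. It then follows that
$$M\simeq\mathrm{fib}\,\pi\simeq\mathrm{cofib}(\epsilon-s)\simeq\mathrm{fib}\,\theta\simeq N^W\oplus\Sigma N^W.$$
Since $W$ is countably infinite, this proves (1).

**Step 1: $1-\pi s$ is invertible.** Each $f_i$ preserves the ideals $(x)$ and $(y)$. So it acts compatibly on the three rings $A=\mathbb S[x,y],\ \mathbb S[x],\ \mathbb S[y]$.

Define an endofunctor $S$ of $(\mathrm{Perf}\,A)^{(W')}$ as follows. It sends the factor $wi$ to the factor $w$ by base change along $f_i$, and to zero if $w$ is empty. By Proposition 3.2(a), $S$ induces $\pi s$ on $M^{W'}$.

Every object is killed by a power of $S$. So $T=\bigoplus_{n\ge0}S^n$ is a well-defined exact functor, and
$$T\simeq\mathrm{id}\oplus ST\simeq\mathrm{id}\oplus TS.$$
Thus $1-S$ is invertible on $E^{W'}(A)$ for all three rings. It is therefore invertible on the joint kernel $M^{W'}$ of the evaluation maps.

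**Step 2: $1-\theta\epsilon$ is invertible.** For $n\ge1$ put $\mathcal D_n=\bigoplus_{|w|=n}\mathrm{Nil}_2$. Define $R:\mathcal D_n\to\mathcal D_{n+1}$ by sending $X$ in the factor $w$ to the pair $(r_1X,r_2X)$ in the factors $(w1,w2)$. By Proposition 3.2(b), we must show that $1-R$ is invertible on the quotient $\nu_2^{W'}$ of $E(\bigoplus_n\mathcal D_n)$.

Put $\mathcal D_n'=\bigoplus_{|w|=n}\mathrm{Nil}$. Define $Z,Z':\mathcal D'_n\to\mathcal D_n$ to be $z_i$ and $z_{3-i}$, respectively, on the factors whose word ends in $i$. By (3.1), both $RZ$ and $RZ'$ factor through $Z$. In particular, the functors $c_{ij}$ make the $\mathcal D'_n$ into a sequence, and $Z$ into a map of sequences.

We claim that $Z$ induces an equivalence $\mathrm{colim}\,\mathcal D'_n\to\mathrm{colim}\,\mathcal D_n$. Both colimits are generated by the copies of $\mathbb S$ in the various factors, so it suffices to compare their graded endomorphism rings. We have
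$$\mathrm{End}_{\mathrm{Nil}}(\mathbb S)\simeq\mathbb S\oplus\Sigma^{-1}\mathbb S,\qquad\mathrm{End}_{\mathrm{Nil}_2}(\mathbb S)\simeq\mathrm{End}_{\mathrm{Nil}}(\mathbb S)^{\otimes2}.$$
Hence $z_1$ and $z_2$ are injective on $\pi_*\mathrm{End}(\mathbb S)$, and their images generate the ring $\pi_*\mathrm{End}_{\mathrm{Nil}_2}(\mathbb S)$. By (3.1), the ring homomorphism induced by $r_j$ lands in the image of $z_j$. So $Z$ is injective on these groups at every stage, and every element lies in its image one stage later. This proves the claim.

The map $Z:E(\bigoplus\mathcal D'_n)\to E(\bigoplus\mathcal D_n)$ is split injective. Let $Q$ be its cokernel. By the claim and Lemma 4.1, $1-R$ is invertible on $Q$.

Finally, $\nu_2^{W'}$ is the cokernel of $Z':E(\bigoplus\mathcal D'_n)\to Q$. As maps to $Q$ we have $RZ'=0$, so
$$(1-R)Z'=Z'=(1-R)^{-1}Z'.$$
Both $1-R$ and its inverse therefore descend to $\nu_2^{W'}$. ∎

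## 6. Proof of Theorem A(2)

Let $H$ be the cokernel of the split injection $Y(z):Y(\mathbf 1)\to Y(\mathrm{Nil})$. We will show that $H\cong\bigoplus_{\mathbb N}H$ and then apply Lemma 4.2.

Let $F_n,V_n:\mathrm{Nil}\to\mathrm{Nil}$ be restriction and extension of scalars along $u\mapsto u^n$. In $\mathsf K$ we have $F_nz=z$ and $V_nz=nz$, so both functors act on $H$. For rings, the following properties of Frobenius and Verschiebung are classical [Fa], [St]. We verify them over $\mathbb S$.

**Lemma 6.1.** *On $H$ we have $F_1=V_1=1$, $F_mF_n=F_{mn}$, $V_mV_n=V_{mn}$, and*
$$F_nV_a=d\,V_{a/d}F_{n/d},\qquad d=\gcd(a,n).$$
*Every section of $H$ is killed by $F_n$ for all sufficiently large $n$.*

*Proof.* The first three relations are clear.

The functor $F_nV_a$ is given by the bimodule $\mathbb S[\mathbb N]$, on which the source variable acts by adding $a$ and the target variable by adding $n$. Splitting into residue classes modulo $d$ gives $F_nV_a=d\,F_{n/d}V_{a/d}$. So we may assume $d=1$.

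In that case $V_aF_n$ is given by the sub-bimodule $\mathbb S[a\mathbb N+n\mathbb N]$. The complement of $a\mathbb N+n\mathbb N$ in $\mathbb N$ is finite. Hence the quotient bimodule has a finite filtration whose graded pieces are copies of $\mathbb S$, with both variables acting by zero. Each piece gives a functor that factors through $z$, and so acts by zero on $H$. This proves the displayed relation.

For the last assertion, put $A=\mathbb S[u]$ and $A_r=A/u^r$. Let $\mathcal N_r$ be the thick subcategory of $A_r$-modules generated by $\mathbb S$. We claim that restriction of scalars gives $\mathrm{colim}\,\mathcal N_r\simeq\mathrm{Nil}$.

Let $J_r$ be the fibre of $A_r\otimes_A\mathbb S\to\mathbb S$. By adjunction there are cofibre sequences, compatible as $r$ grows,
$$\mathrm{map}_{A_r}(\mathbb S,\mathbb S)\to\mathrm{map}_A(\mathbb S,\mathbb S)\to\mathrm{map}_{A_r}(J_r,\mathbb S).$$
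Give $u$ weight one. Since $A_r\otimes_A\mathbb S$ is the cofibre of $u$ on $A_r$, the module $J_r$ is concentrated in weight $r$. The graded $A_{r+1}$-module $J_{r+1}$ is built from free modules on generators of weight greater than $r$. So the transition map $J_{r+1}\to J_r$ is null. The right-hand terms therefore have colimit zero, which proves the claim.

A section of $H$ is represented by a functor from a compact category to $\mathrm{Nil}$. This functor factors through some $\mathcal N_r$. For $n\ge r$, the map $A\to A_r$ given by $u\mapsto u^n$ factors through the augmentation. So the restriction of $F_n$ to $\mathcal N_r$ factors through $z$. ∎

**Lemma 6.2.** *There is an isomorphism of presheaves $H\cong H^{(\mathbb N)}:=\bigoplus_{\mathbb N}H$.*

*Proof.* We construct a split surjection $p:H\to H^{(\mathbb N)}$ using infinite series of operators, as in Cartier's theory of formal groups [Ca].

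Let $L$ be the free abelian group on symbols $e_{i,m}$, for $i\in\mathbb N$ and $m\ge1$. Put $e_{i,m}V_a=e_{i,ma}$. We interpret $e_{i,m}$ as the map $\mathrm{in}_iV_m:H\to H^{(\mathbb N)}$.

A *series* is a formal sum $g=\sum_{n\ge1}c_nF_n$ with $c_n\in L$. It has *order at least $r$* if $c_n=0$ for $n<r$. By Lemma 6.1, every series defines a map of presheaves $H\to H^{(\mathbb N)}$. Its composites with $F_a$ and $V_a$ are represented by the series
$$gF_a=\sum_nc_nF_{na},\qquad gV_a=\sum_n d_n\,(c_nV_{a/d_n})\,F_{n/d_n},\quad d_n=\gcd(a,n).$$
In the second sum, each $F_m$ occurs only finitely often. The coefficient of $F_1$ in $gV_a$ is
$$w_a=\sum_{n\mid a}n\,c_nV_{a/n}.$$

*Construction of $p$.* Enumerate the basis of $L$ as $b_1,b_2,\dots$. We choose the coefficients of $p=\sum c_nF_n$ recursively, starting with $c_1=0$. For $j\ge1$,
$$w_{2j+1}-w_{2j}=(2j+1)c_{2j+1}-2j\,c_{2j}+\eta_j,$$
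where $\eta_j$ involves only the $c_n$ with $n<2j$. Set
$$c_{2j}=c_{2j+1}=b_j-\eta_j.$$
Then $w_{2j+1}-w_{2j}=b_j$.

Define an additive map $\phi:L\to\bigoplus_a\mathbb ZV_a$ by $\phi(b_j)=V_{2j+1}-V_{2j}$. For every $c\in L$, the coefficient of $F_1$ in $p\phi(c)$ is $c$. Consequently
$$(p\phi(c))F_n-cF_n\quad\text{has order at least }n+1.\tag{6.1}$$

*Construction of a section.* Fix $i$ and put $g_1=e_{i,1}F_1$. Recursively, let $\gamma_n$ be the coefficient of $F_n$ in $g_n$, and put
$$g_{n+1}=g_n-(p\phi(\gamma_n))F_n.$$
By (6.1), $g_n$ has order at least $n$. Define $q_i=\sum_n\phi(\gamma_n)F_n:H\to H$.

Let $\xi$ be a section of $H$, and choose $r$ with $F_n\xi=0$ for all $n\ge r$. Then
$$\mathrm{in}_i\xi-pq_i\xi=g_r\xi=0.$$
So the maps $q_i$ together give a section of $p$.

Write $H\cong H^{(\mathbb N)}\oplus H'$. The Eilenberg swindle gives
$$H\cong H^{(\mathbb N)}\oplus H^{(\mathbb N)}\oplus H'\cong H^{(\mathbb N)}\oplus H\cong H^{(\mathbb N)}.\qquad∎$$

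*Proof of Theorem A(2).* We have $\mathrm{Nil}\simeq\mathrm{Perf}\,B$, where $B=\mathrm{End}_{\mathrm{Nil}}(\mathbb S)$ has countable homotopy groups. So $B$ is obtained from $\mathbb S$ by attaching countably many $\mathbb E_1$-cells. It is thus the colimit of a sequence of finite cell rings $\mathbb S=B_0\to B_1\to\cdots$.

The categories $\mathcal C_n=\mathrm{Perf}\,B_n$ are compact, because an exact functor out of $\mathcal C_n$ is an object $X$ together with a ring map $B_n\to\mathrm{End}(X)$. Their colimit is $\mathrm{Nil}$, and the functor $\mathcal C_0=\mathbf 1\to\mathrm{Nil}$ is $z$.

Put $\mathcal C=\bigoplus\mathcal C_n$, and consider the morphism
$$d=(1-\sigma,\ \mathrm{in}_0):\mathcal C\oplus\mathbf 1\to\mathcal C$$
in $\mathsf K$. The map $Y(1-\sigma)$ is injective with cokernel $Y(\mathrm{Nil})$. Hence $Y(d)$ is injective with cokernel $H$. By Lemma 4.1, the cofibre of $E(d)$ is $\nu$.

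Now put $d'=d\otimes\mathbf 1^{(\mathbb N)}$. Then $Y(d')$ is injective with cokernel $H^{(\mathbb N)}$. The cofibre of $E(d')=E^{\mathbb N}(d)$ is $\nu^{\mathbb N}$.

Lemmas 6.2 and 4.2 give $\nu\simeq\nu^{\mathbb N}$. By Theorem 2.1,
$$N\simeq\Sigma\nu\simeq\Sigma\nu^{\mathbb N}\simeq N^{\mathbb N}.\qquad∎$$

## 7. Conclusion

*Proof of Theorem A(3).* Since $\mathcal A^{(\mathbb N)}\simeq\mathcal A^{(\mathbb N)}\oplus\mathcal A^{(\mathbb N)}$, parts (1) and (2) give equivalences of functors
$$NE\simeq NE\oplus NE,\qquad N^2E\simeq NE\oplus\Sigma NE.$$
Apply $N$ repeatedly to the second equivalence, and use the first to remove multiplicities. This gives
$$N^jE\simeq\bigoplus_{i=0}^{j-1}\Sigma^iNE\qquad(j\ge1).$$
Iterating the splitting $E(\mathcal A[t])=E(\mathcal A)\oplus NE(\mathcal A)$ gives
$$E(\mathcal A[t_1,\dots,t_m])\simeq E(\mathcal A)\oplus\bigoplus_{j=1}^m\big(N^jE(\mathcal A)\big)^{\oplus\binom mj}.$$
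Substituting, and removing multiplicities once more, proves (3). ∎

*Proof of the corollaries.* By (3), the map $E_n^b(\mathcal A)\to E^b_n(\mathcal A[t_1,\dots,t_m])$ is split injective with cokernel $\bigoplus_{i=0}^{m-1}NE^b_{n-i}(\mathcal A)$. The sum in (3) is finite, so no condition on $b$ is needed. This proves Corollary B.

Corollary C follows from (2) and (3), applied to nonconnective $K$-theory of perfect complexes, because $K$-theory preserves coproducts. ∎

**Sharpness.** No fixed number of variables detects $E_n$-regularity in degree $n$. For cyclic homology over $\mathbb Q$, the group $NHC_q(\mathbb Q)$ is nonzero exactly when $q=0$. So $HC_m(\mathbb Q)$ is unchanged by adjoining $m$ variables, but changes when $m+1$ are adjoined.

The localizing hypothesis cannot be weakened to additivity. The Eilenberg–Mac Lane spectrum of $K_0$ is a continuous additive invariant $E$ for which every category is $E_1$-regular. However, $\mathbb Q[t^2,t^3]$ is not $E_0$-regular.
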